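\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\A}{\mathcal{A}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Sp}{\mathfrak{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Kinv}{\mathcal{K}_{\rm inv}}
\newcommand{\id}{{\rm id}}
\newcommand{\Av}{\mathop{\rm Av}\nolimits}
\newcommand{\dimo}{\noindent{\bf Proof.\ }}
\newcommand{\qed}{\hfill (q.e.d.)\medskip}
\newtheorem{definition}{Definition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{remark}[definition]{Remark}
\newtheorem{example}[definition]{Example}

\begin{document}

\title{\bf APPROACH TO EQUILIBRIUM OF OPEN QUANTUM LATTICE SYSTEMS
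AT EVERY TEMPERATURE AND COUPLING}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the exact Hamiltonian evolution of a quantum spin system on $\Z^d$, with a
translation invariant finite range interaction, whose sites are linearly coupled to
bosonic reservoirs with inverse temperature $\beta$ and strictly positive spectral
density. We assume an algebraic irreducibility condition, which holds for every
interaction if the coupling operators generate the one-site algebra. We prove that
every translation invariant initial state of the spins approaches the set of
$\beta$-KMS states of the coupled system. There is no restriction on the dimension,
the temperature or the coupling strength. In a large finite box, and for an arbitrary
initial state of the spins, almost all sites are close to equilibrium outside a set of
times whose length is bounded independently of the box and of the state. The proof shows
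that the detailed balance relation of Lindblad operators becomes true, at large times,
for the incoming and outgoing fields of the reservoirs.
\end{abstract}

\noindent
{\small Keywords: Quantum detailed balance, KMS state, approach to equilibrium,
quantum spin system}

\section{Introduction}

Detailed balance is the mechanism by which a heat bath imposes its temperature on a
system. For a finite quantum system in the weak coupling limit this is well understood.
The reduced evolution is a Quantum Markov Semigroup (QMS) satisfying detailed balance
with respect to the Gibbs state $\rho$ (Davies\cite{Da}, Kossakowski, Frigerio, Gorini
and Verri\cite{KFGV}). Fagnola and Umanit\`a\cite{FU} characterised the generators of
all norm continuous detailed balance QMSs. Their Lindblad operators can be chosen so that
\begin{equation}\label{eq-priv}
\rho L_k=\lambda_kL_k\rho,\qquad \lambda_k>0 .
\end{equation}
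If these operators generate the whole algebra, every state converges to $\rho$
(Frigerio\cite{Fr}).

The question behind this theory is whether a macroscopic body in contact with a heat bath
reaches thermal equilibrium. The semigroup does not answer it. The weak coupling limit is
taken at fixed volume, whereas a real body is large and its coupling is fixed. Even the
equilibrium state depends on the coupling (see Ref.\cite{TMCA}).

Earlier rigorous work goes in three directions. Return to equilibrium under the
Hamiltonian evolution was proved for a finite system at small coupling by Jak\v si\'c and
Pillet\cite{JP96}, Bach, Fr\"ohlich and Sigal\cite{BFS} and Derezi\'nski and
Jak\v si\'c\cite{DJ}, and for one spin with small tunnelling by K\"onenberg, Merkli and
Song\cite{KMS}; Ref.\cite{Mini} is a recent survey. There the initial state is normal with
respect to the equilibrium state. For lattice systems, fast relaxation is known at high
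temperature and in one dimension for specially designed Markovian evolutions
(Chen, Kastoryano and Gily\'en\cite{CKG} introduced the generators; see Chen, Ding and
Lu\cite{CDL} and Ding, Li and Zhang\cite{DLZ}). Finally, Jak\v si\'c, Pillet and
Tauber\cite{JPT} and Jak\v si\'c, Pillet and Szczepanek\cite{JPS} obtained structural
results on the approach to equilibrium of isolated lattice systems, where the initial state
is out of equilibrium everywhere.

Here we prove approach to equilibrium for open lattice systems, with no Markov
approximation and no small parameter. Our main results are Theorems \ref{th-finite} and
\ref{th-infinite}. The second says that, for every translation invariant initial state of
the spins, all limit points of the state as $t\to+\infty$ are KMS states at the temperature
of the reservoirs. No time average is taken, and critical points and phase coexistence are
allowed. The first treats arbitrary initial states in a finite box, and bounds the total
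time spent out of equilibrium uniformly in the volume. It follows that a local observable
converges to its thermal value unless there is a first order transition in the conjugate
field, and that the whole state converges when $d=1$ (Corollary \ref{cor}). This is the
quantum and Hamiltonian counterpart of the theorem of Holley\cite{Ho} on the stochastic
Ising model. Like his, our argument gives no rate.

We replace the operators $L_k$ by the incoming and outgoing fields of the reservoirs.
A locally normal state satisfying the analogue of (\ref{eq-priv}) for both families is KMS
(Theorem \ref{th-DB-KMS}). For incoming fields the relation is inherited from the initial
state. For outgoing fields we show that each violation of it would allow one to lower the
free energy by a definite amount, acting only on radiation that has already left the spins
(Theorem \ref{th-defect}). As the free energy per site is finite, violations are rare.

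Several ingredients are borrowed. Asymptotic fields are standard in scattering theory
(see Derezi\'nski and G\'erard\cite{DG}), and the formula for their difference is the
input-output relation of Gardiner and Collett\cite{GC}. Jak\v si\'c and Pillet\cite{JP98}
used the scattering structure of the bath to prove mixing of finite classical systems at
arbitrary coupling. The use of a finite free energy per site is Holley's; Bergamaschi, Chen
and Vazirani\cite{BCV} derive approximate detailed balance for QMSs in a similar way. The
work done by a unitary operation is computed as in Pusz and Woronowicz\cite{PW}.

Section \ref{s-markov} recalls the Markovian argument and Section \ref{s-model} introduces
the model. The asymptotic fields are constructed in Section \ref{s-fields} and related to
the KMS condition in Section \ref{s-KMS}. Section \ref{s-defect} contains the entropy
argument, Section \ref{s-main} the main theorems and Section \ref{s-ex} some examples.

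\section{The Markovian case}\label{s-markov}

For a classical reversible spin flip process the free energy of a box is at most
proportional to its volume. Up to boundary terms, it decreases at a rate which is a sum of
non-negative contributions of the sites. The contribution of a site vanishes when the flip
at that site is in detailed balance with the current state. Hence the limit points of a
translation invariant state satisfy detailed balance at every site, which means that they
are Gibbs states.

The last step has a non-commutative form. Let $\tau$ be a one-parameter group of
automorphisms of a $C^*$-algebra $\A$, and let $\beta>0$.

\begin{definition}
An entire analytic element $B$ is {\em balanced} in the state $\mu$ if
\begin{equation}\label{eq-bal}
\mu(A\,\tau_{i\beta}(B))=\mu(BA)\qquad\hbox{for all }A\in\A .
\end{equation}
\end{definition}

Balanced elements form an algebra, since
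\[
\mu(A\tau_{i\beta}(B_1)\tau_{i\beta}(B_2))=\mu(B_2A\tau_{i\beta}(B_1))=\mu(B_1B_2A).
\]

\begin{remark}\rm
For a finite system with Gibbs state $\rho$ we have $\tau_{i\beta}(B)=\rho B\rho^{-1}$. An
operator $L_k$ satisfying (\ref{eq-priv}) is balanced in the state with density $\varrho$
exactly when $\varrho L_k=\lambda_kL_k\varrho$. Then $\rho^{-1}\varrho$ commutes with
$L_k$, and so $\varrho=\rho$ if the $L_k$ generate the algebra.
\end{remark}

A Hamiltonian evolution has no Lindblad operators and conserves the free energy. We must
find a substitute for both parts of the argument.

\section{The lattice system and its reservoirs}\label{s-model}

Fix $\beta>0$ and integers $d,m\ge1$, $q\ge2$. For finite $X\subset\Z^d$ let
$\Sp_X=\bigotimes_{x\in X}M_q(\mathbb{C})$, and let $\Sp=\bigcup_X\Sp_X$. Let
$\Phi(X)=\Phi(X)^*\in\Sp_X$ be a translation invariant interaction of finite range. We write
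$H_\Lambda=\sum_{X\subset\Lambda}\Phi(X)$ and, for local $Y$, $[H,Y]=\sum_X[\Phi(X),Y]$.

A reservoir is a free Bose field with test functions in
$\mathsf{f}=L^2((0,\infty),(1+k^{-1})dk)$. Put $\langle f,f'\rangle=\int\bar ff'dk$ and
$f_t(k)=e^{itk}f(k)$. The fields satisfy $[\varphi(f),\varphi(f')]=i\,{\rm Im}\langle
f,f'\rangle$, and $W(f)=e^{i\varphi(f)}$. Let $\R$ be the von Neumann algebra generated by
the $W(f)$ in the GNS representation of the state
\[
\omega_R(W(f))=\exp\left(-\tfrac14\langle f,\coth(\beta k/2)f\rangle\right),
\]
and let $\tau^R_t(W(f))=W(f_t)$. We recall (Araki and Woods\cite{AW}, see also
Ref.\cite{DJ}) that $f\mapsto W(f)$ is strongly continuous on $\mathsf f$, that $\omega_R$
is a faithful $\beta$-KMS state, and that
$\omega_R(b\,\tau^R_t(b'))\to\omega_R(b)\omega_R(b')$ as $|t|\to\infty$. Both $\R$ and
$\R\bar\otimes\R$ are injective factors of type III$_1$ with separable predual.

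Each site $x$ carries $m$ reservoirs, labelled by $j=(x,a)$ with $1\le a\le m$. The copy of
$b\in\R$ in the $j$-th reservoir is denoted by $b_j$. Let $\A_X$ be the von Neumann tensor
product of $\Sp_X$ and the reservoirs of $X$, let $\A$ be the $C^*$-inductive limit of the
$\A_X$, and let $\theta_y$ be the translations. A functional on $\A$ is {\em locally normal}
if it is normal on each $\A_X$.

The coupling is given by self-adjoint matrices $Q_1,\dots,Q_m\in M_q(\mathbb C)$, of
arbitrary size, and by smooth, strictly positive functions $g_1,\dots,g_m$ on $(0,\infty)$
with
\[
\int_0^\infty(k^2+k^{-1})\,g_a(k)^2dk<\infty .
\]
For instance $g_a(k)^2=k^se^{-k}$ is allowed for every $s>0$. For $j=(x,a)$ let $Q_j$ be the
copy of $Q_a$ at $x$, $g_j=g_a$ and $\kappa_j=\int k^{-1}g_j^2\,dk$. The coupling in $X$ is
\[
V_X=\sum_{j=(x,a),\ x\in X}\left(Q_j\varphi_j(g_j)+\tfrac12\kappa_jQ_j^2\right).
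\]
The last term is the customary counterterm; it can be compensated by a change of $\Phi$.

\begin{definition}\label{def-irr}
The model is {\em irreducible} if $\Sp$ is the only unital $*$-subalgebra of $\Sp$ which
contains all $[Q_j,Q_{j'}]$ and $[H,Q_j]$ and is stable under $[H,\cdot]$ and all
$[Q_j,\cdot]$.
\end{definition}

This holds for every $\Phi$ if $Q_1,\dots,Q_m$ generate $M_q(\mathbb C)$ (Example
\ref{ex-full}).

Let $\tau^0$ act as $\tau^R$ on each reservoir and trivially on the spins. For finite
$\Lambda\subset X$ and $A\in\A_X$ put $\tau^\Lambda_t(A)=\Gamma_t\tau^0_t(A)\Gamma_t^*$,
where the unitary $\Gamma_t\in\A_X$ solves
$\dot\Gamma_t=i\Gamma_t\tau^0_t(V_X+H_\Lambda)$, $\Gamma_0=1$. Its Dyson series converges on
$\bigcap_s{\rm Dom}(e^{s\mathsf N})$, where $\mathsf N$ is the number operator of the
Araki--Woods representation. This domain is invariant under $\Gamma_t$, $\Gamma_t^*$ and the
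Weyl operators. We write $\alpha=\tau^\emptyset$ for the evolution of independent sites.

The next statement collects known results. Part (1) is in Derezi\'nski, Jak\v si\'c and
Pillet\cite{DJP} (Sect.~5) and Ref.\cite{DJ}. Part (2) is the Lieb--Robinson bound with
unbounded one-site terms (Nachtergaele, Sims and Young\cite{NSY}, Sect.~3).

\begin{theorem}\label{th-known}
\begin{enumerate}
\item On $\A_{\{0\}}$ the group $\alpha$ has a faithful normal $\beta$-KMS state $\nu$. If
$\omega_0$ is the product of the normalised trace and $\omega_R^{\otimes m}$, the relative
entropy $S(\omega_0|\nu)$ is finite.
\item The norm limit $\tau_t(A)=\lim_{\Lambda\uparrow\Z^d}\tau^\Lambda_t(A)$ exists and
defines a group of automorphisms of $\A$. There are $C,v>0$ such that, for all $\Lambda$,
$A\in\A_X$ and $B\in\A_Y$,
\begin{eqnarray*}
\|[\tau^\Lambda_t(A),B]\|&\le&C|X|\,\|A\|\,\|B\|\,e^{v|t|-{\rm dist}(X,Y)},\\
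\|\tau_t(A)-\tau^\Lambda_t(A)\|&\le&C|X|\,\|A\|\,e^{v|t|-{\rm dist}(X,\Lambda^c)} .
\end{eqnarray*}
\end{enumerate}
\end{theorem}

We allow $\Lambda=\Z^d$, with $\tau^{\Z^d}=\tau$. By the last bound, $t\mapsto\tau_t(A)$ is
strongly continuous in every locally normal representation. Moreover, for
$F\in L^1(\mathbb R)$, the integral $\tau_F(A)=\int F(t)\tau_t(A)dt$ exists in $\A$, and
composition with $\tau_t$ or $\tau_F$ preserves local normality. Let $\mathcal F$ be the
space of functions with Fourier transform in $C_c^\infty(\mathbb R)$.

\begin{definition}
An {\em initial state} is the product $\rho$ of an arbitrary state of the spins and the
state $\omega_R$ on every reservoir. We denote by $\K$ the set of locally normal states
$\mu$ satisfying the KMS condition
\begin{equation}\label{eq-KMS}
\int F(t-i\beta)\,\mu(A\tau_t(B))\,dt=\int F(t)\,\mu(\tau_t(B)A)\,dt
\end{equation}
for all $A,B\in\A$ and $F\in\mathcal F$, and by $\Kinv$ its translation invariant elements.
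\end{definition}

Condition (\ref{eq-KMS}) is equivalent to the usual one with analytic functions in a strip
(Ref.\cite{BR}, Sect.~5.3.1).

We shall use the following properties of the relative entropy of normal states (Ohya and
Petz\cite{OP}, Chapters 5 and 12). It is non-negative and decreases under restriction to a
subalgebra. If $\mu$ has marginals $\mu_x$, then
\begin{equation}\label{eq-S1}
S(\mu|\otimes_x\omega_x)=S(\mu|\otimes_x\mu_x)+\sum_xS(\mu_x|\omega_x).
\end{equation}
For a mixture $\bar\mu=\sum p_l\mu_l$ Donald's identity reads
$\sum p_lS(\mu_l|\omega)=S(\bar\mu|\omega)+\sum p_lS(\mu_l|\bar\mu)$. Together with
Pinsker's inequality it gives
\begin{equation}\label{eq-S2}
S\left(\tfrac12(\mu+\mu')\big|\omega\right)\le\tfrac12S(\mu|\omega)+\tfrac12S(\mu'|\omega)
-\tfrac18\|\mu-\mu'\|^2 .
\end{equation}
If $\omega$ is a faithful normal $\beta$-KMS state of a $W^*$-dynamics with generator
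$\delta$ and $P$ is a self-adjoint element of the algebra, then $\delta+i[P,\cdot]$ has a
faithful normal $\beta$-KMS state $\omega^P$, and
\begin{equation}\label{eq-S3}
S(\mu|\omega^P)=S(\mu|\omega)+\beta\mu(P)+z_\omega(P),\qquad|z_\omega(P)|\le\beta\|P\|,
\end{equation}
with $z_\omega(P)$ independent of $\mu$. A dynamics on a factor has at most one normal
$\beta$-KMS state.

Put $\nu_X=\nu^{\otimes X}$, and let $\omega_\Lambda=\nu_\Lambda^{H_\Lambda}$ be the KMS
state of $\tau^\Lambda$ on $\A_\Lambda$. The symbol $S_X$ denotes the relative entropy of
restrictions to $\A_X$. We omit the sign $\circ$ in compositions.

\begin{lemma}\label{lem-ent}
There is a constant $C_0$ such that, for every finite $\Lambda$, initial state $\rho$, time
$t$ and cube $X$,
\begin{equation}\label{eq-ent}
S_\Lambda(\rho|\omega_\Lambda)\le C_0|\Lambda|,\qquad
\sum_{y:\,y+X\subset\Lambda}S_X(\rho\tau^\Lambda_t\theta_y|\nu_X)\le C_0|X||\Lambda| .
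\end{equation}
\end{lemma}

\dimo The one-site marginals satisfy $\rho_x\le q\,\omega_0$. Donald's identity gives
$S(\rho_x|\nu)\le q(S(\omega_0|\nu)+\log2)$. The quantity
$S_\Lambda(\rho|\otimes_x\rho_x)$ involves only the spins and is at most $|\Lambda|\log q$.
Thus $S_\Lambda(\rho|\nu_\Lambda)=O(|\Lambda|)$ by (\ref{eq-S1}). By (\ref{eq-S3}),
exchanging $\nu_\Lambda$ and $\omega_\Lambda$ costs at most $2\beta\|H_\Lambda\|=O(|\Lambda|)$.
This proves the first bound. Since $\omega_\Lambda$ is invariant, it also proves
$S_\Lambda(\rho\tau^\Lambda_t|\nu_\Lambda)\le C_0|\Lambda|$. Now divide the translates of $X$
into $|X|$ families of disjoint cubes and apply (\ref{eq-S1}) to each family.
\qed

Call a state $\mu$ {\em $c$-regular on $X$} if
\begin{equation}\label{eq-reg}
\mu(P)\log\frac1{\nu_X(P)}\le c+\log2\qquad\hbox{for all projections }0\ne P\in\A_X .
\end{equation}
This follows from $S_X(\mu|\nu_X)\le c$, by restriction to the algebra generated by $P$. The
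condition is weakly* closed and can be averaged in the pair $(\mu,c)$. It implies that $\mu$
is normal on $\A_X$, because $\mu(P_l)\to0$ along every net of projections decreasing to $0$.

\section{The asymptotic fields}\label{s-fields}

Let $\mathcal D=C_c^\infty(0,\infty)$. For $f\in\mathcal D$ and a fixed $j$ the function
$c_f(t)={\rm Im}\langle f,(g_j)_t\rangle$ is in the Schwartz class, and
\begin{equation}\label{eq-motion}
\tau^\Lambda_t(W_j(f_{-t}))-\tau^\Lambda_s(W_j(f_{-s}))
=i\int_s^tc_f(u)\,\tau^\Lambda_u(Q_j)\,\tau^\Lambda_u(W_j(f_{-u}))\,du .
\end{equation}
Indeed, for finite $\Lambda$ the first term is $\Gamma_tW_j(f)\Gamma_t^*$, and
$[\tau^0_t(V_X+H_\Lambda),W_j(f)]=c_f(t)Q_jW_j(f)$. The case $\Lambda=\Z^d$ follows by
taking the limit. Hence the norm limits
\[
W_j^{\Lambda,\pm}(f)=\lim_{t\to\pm\infty}\tau^\Lambda_t(W_j(f_{-t}))
\]
exist. The sign $+$ gives the {\em outgoing} and the sign $-$ the {\em incoming} Weyl
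operators. We drop $\Lambda$ from the notation when $\Lambda=\Z^d$.

Let $\W_0$ be the unital $*$-algebra generated by the $\tau^R_F(W(f))$ with $F\in\mathcal F$
and $f\in\mathcal D$, and let $\W$ be its norm closure. The algebra $\W_0$ is $\sigma$-weakly
dense in $\R$, consists of entire elements and is invariant under $\tau^R_z$,
$z\in\mathbb C$. From $\|[W(f),W(f'_t)]\|\le|\langle f,f'_t\rangle|$ and the Leibniz rule we
get, for $b,b'\in\W_0$ and every $N$,
\begin{equation}\label{eq-free}
\|[b,\tau^R_t(b')]\|\le C_N(1+|t|)^{-N}.
\end{equation}

\begin{proposition}\label{prop-fields}
For $b\in\W$ the norm limits
$\gamma_j^{\Lambda,\pm}(b)=\lim_{t\to\pm\infty}\tau^\Lambda_t(\tau^R_{-t}(b)_j)$ exist. They
define $*$-homomorphisms from $\W$ to $\A$ with
$\tau^\Lambda_t\gamma^{\Lambda,\pm}_j=\gamma^{\Lambda,\pm}_j\tau^R_t$, and the ranges of
$\gamma^{\Lambda,+}_j$ and $\gamma^{\Lambda,+}_{j'}$ commute if $j\ne j'$.

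Let $b\in\W_0$, and let $A$ belong to the algebra $\mathcal C$ generated by $\Sp$ and the
copies of $\W_0$. Then, with $j=(x,a)$ and constants independent of $\Lambda,x,y,t$:
\begin{enumerate}
\item $\|\gamma_j^{\Lambda,\pm}(b)-\tau^\Lambda_t(\tau^R_{-t}(b)_j)\|\le C_N(1+|t|)^{-N}$ for
$\pm t\ge0$;
\item $\|\gamma_j^{\Lambda,\pm}(b)-\gamma_j^\pm(b)\|\to0$ as ${\rm dist}(x,\Lambda^c)\to\infty$;
\item $\|[\gamma_j^{\Lambda,+}(b),\tau^\Lambda_t(\theta_yA)]\|\le C_N(1+|x-y|+t)^{-N}$ for
$t\ge0$.
\end{enumerate}
\end{proposition}

\dimo For $b=\tau^R_F(W(f))$ we have
\[
\tau^\Lambda_t(\tau^R_{-t}(b)_j)=\int F(s)\,\tau^\Lambda_s\tau^\Lambda_{t-s}(W_j(f_{s-t}))\,ds .
\]
By (\ref{eq-motion}) this converges to $\tau^\Lambda_F(W_j^{\Lambda,\pm}(f))$ at the rate
(1), since $F$ and $c_f$ decrease rapidly. The maps
$b\mapsto\tau^\Lambda_t(\tau^R_{-t}(b)_j)$ are $*$-homomorphisms, with commuting ranges for
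different $j$. Thus (1) extends to $\W_0$, the convergence extends to $\W$, and the
algebraic assertions follow. Part (2) follows from (1) and Theorem \ref{th-known} (2).

The norm in (3) equals $\|[\tau^\Lambda_{-t}\gamma^{\Lambda,+}_j(b),\theta_yA]\|$. By (1),
for every $s\ge0$ it is at most
\[
\|[\tau^\Lambda_s(\tau^R_{-t-s}(b)_j),\theta_yA]\|+C_N(1+t+s)^{-N}.
\]
Taking $s=0$ and using (\ref{eq-free}) we find the bound $C_N(1+t)^{-N}$. Taking
$s=|x-y|/2v$ and using the Lieb--Robinson bound we find $C_N(1+|x-y|)^{-N}$. The smaller of
the two gives (3).
\qed

\section{Detailed balance and the KMS condition}\label{s-KMS}

In this section $\Lambda=\Z^d$. We represent $\A$ on the direct sum of the GNS spaces of all
locally normal states. This representation is normal on each $\A_X$. Each $\tau_t$ extends
to an automorphism of $\A''$, since it permutes the locally normal states.

\begin{proposition}\label{prop-gen}
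If the model is irreducible, the von Neumann algebra $\G$ generated by all
$\gamma_j^+(\W_0)$ and $\gamma_j^-(\W_0)$ is $\A''$.
\end{proposition}

\dimo The algebra $\G$ is $\tau$-invariant. It contains $\tau_F(W_j^\pm(f))$ for all
$F\in\mathcal F$, hence also $W_j^\pm(f)$, for $f\in\mathcal D$.

{\em Step 1: $\tau_t(Q_j)-Q_j\in\G$.} Iterating (\ref{eq-motion}) from $s=-\infty$ we find,
in norm and uniformly in $t$,
\begin{equation}\label{eq-io}
\tau_t(W_j(\epsilon f_{-t}))\,W_j^-(\epsilon f)^*
=1+i\epsilon\int_{-\infty}^tc_f(u)\tau_u(Q_j)\,du+O(\epsilon^2).
\end{equation}
Letting $t\to+\infty$ and then $\epsilon\to0$ we see that $\tau_{c_f}(Q_j)\in\G$. Since $g_j$
is smooth and strictly positive, the complex span of the $c_f$ consists of all functions with
Fourier transform in $C_c^\infty(\mathbb R\setminus\{0\})$. These are dense in
$\{F\in L^1:\int F=0\}$, so $\tau_F(Q_j)\in\G$ whenever $\int F=0$. Now take
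$F=F_n(\cdot-t)-F_n$, where $F_n$ is an approximate identity.

{\em Step 2: the shifted fields.} For $f\in\mathsf f$ put
\[
\psi_j(f)=\varphi_j(f)+{\rm Re}\langle f,g_j/k\rangle\,Q_j,\qquad \Psi_j(f)=e^{i\psi_j(f)} .
\]
If $f\in\mathcal D$, then $\int_{-\infty}^0c_f=-{\rm Re}\langle f,g_j/k\rangle$. Thus
(\ref{eq-io}) at $t=0$ gives
\[
\Psi_j(\epsilon f)=e^{i\epsilon T}W_j^-(\epsilon f)+O(\epsilon^2),\qquad
T=\int_{-\infty}^0c_f(u)\left(\tau_u(Q_j)-Q_j\right)du\in\G .
\]
It follows that $\Psi_j(f)=\Psi_j(f/n)^n=\lim_n(e^{iT/n}W_j^-(f/n))^n\in\G$. By strong
continuity $\Psi_j(f)\in\G$ for all $f\in\mathsf f$.

Conjugation by $\Psi_j(sg_j)$ acts on $\Sp$ as conjugation by $e^{is\kappa_jQ_j}$. Hence
$\G\cap\Sp$ is stable under $[Q_j,\cdot]$. For $j\ne j'$ the Weyl operators cancel in the
group commutator of $\Psi_j(sg_j)$ and $\Psi_{j'}(sg_{j'})$. Its term of order $s^2$ shows
that $[Q_j,Q_{j'}]\in\G$.

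{\em Step 3: commutators with $H$.} Let $Y$ be either one of the $Q_j$ or a self-adjoint
element of $\G\cap\Sp$. In both cases $\tau_t(Y)-Y\in\G$, and $Y_j=i[Q_j,Y]\in\G\cap\Sp$ for
all $j$. We claim that $[H,Y]\in\G$. Let $Y\in\Sp_X$, and let $j$ run over the reservoirs of
$X$. For local $B$ we have Duhamel's formula
\[
\tau_t(B)-\alpha_t(B)=\int_0^t\tau_s\left(i[H,\alpha_{t-s}(B)]\right)ds .
\]
It shows that $\tau_s-\alpha_s=O(s)$ in norm on each local algebra, and then that
$t^{-1}(\tau_t(Y)-\alpha_t(Y))\to i[H,Y]$ strongly as $t\to0$. On
$\bigcap_j{\rm Dom}(\varphi_j(g_j))$ consider the symmetric operator
\[
D=i[V_X,Y]=\sum_j\left(Y_j\,\psi_j(g_j)+\tfrac12\kappa_j[Q_j,Y_j]\right).
\]
We have $t^{-1}(\alpha_t(Y)-Y)\xi\to D\xi$ for $\xi$ in a dense subspace of the Hilbert
space. In the Araki--Woods representation of $\A_X$ this follows from the Dyson series, and
any normal representation is contained in a multiple of that one.

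Let $B\in\G'$, and let $\xi,\xi'$ lie in this subspace. Since $B$ commutes with
$\tau_t(Y)-Y$,
\[
\langle(i[H,Y]+D)\xi',B\xi\rangle=\langle\xi',B(i[H,Y]+D)\xi\rangle .
\]
Each $\psi_j(g_j)$ is affiliated with $\G$ and has the same domain as $\varphi_j(g_j)$. Hence
$B$ preserves the domain of $D$ and commutes with $D$ there. The terms with $D$ therefore
cancel, and $B$ commutes with $[H,Y]$. This proves the claim.

By irreducibility $\Sp\subset\G$. Step 2 now gives $W_j(f)\in\G$ for all $j$ and $f$, so
$\G=\A''$.
\qed

\begin{definition}
An incoming $(-)$ or outgoing $(+)$ {\em defect} is an observable
\begin{equation}\label{eq-defect}
Z=A\,\gamma_j^\pm(\tilde b)-\gamma_j^\pm(b)\,A,\qquad
A\in\mathcal C,\quad b\in\W_0,\quad\tilde b=\tau^R_{i\beta}(b).
\end{equation}
\end{definition}

\begin{theorem}\label{th-DB-KMS}
If the model is irreducible, every locally normal state $\mu$ which vanishes on all defects
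belongs to $\K$.
\end{theorem}

\dimo By local normality, $\mu$ vanishes on (\ref{eq-defect}) for all $A\in\A$. So the
$\gamma_j^\pm(b)$ are balanced in $\mu$, and so is every element $B$ of the $\tau$-invariant
$*$-algebra $\mathcal P$ that they generate. For such $B$ the entire function
$z\mapsto\tau_z(B)$ is bounded on horizontal strips and
$\mu(A\tau_{t+i\beta}(B))=\mu(\tau_t(B)A)$. A shift of the contour gives (\ref{eq-KMS}).

Fix $A$ and $F$. By polarisation, each side of (\ref{eq-KMS}) is, as a function of $B$, a
linear combination of positive locally normal functionals. It is therefore $\sigma$-weakly
continuous in our representation. Since $\mathcal P$ is $\sigma$-weakly dense in $\A''$ by
Proposition \ref{prop-gen}, (\ref{eq-KMS}) holds for all $B\in\A$.
\qed

Note that $\mu$ was not assumed to be stationary or faithful.

\section{Detailed balance at large times}\label{s-defect}

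We now show that defects have small expectation at most sites and times. Our tool is an
operation which exchanges given observables of a reservoir with those of a fresh one, at an
arbitrarily small cost in work. The auxiliary system is $\hat\R=\R\otimes M_2(\mathbb C)$,
with dynamics $\hat\tau=\tau^R\otimes\id$ and KMS state
$\hat\omega=\omega_R\otimes\frac12{\rm tr}$. The letter $\delta$ denotes the generator of
the product dynamics on whichever tensor product is considered, and $\odot$ is the algebraic
tensor product.

\begin{lemma}\label{lem-swap}
Let $b,\tilde b\in\W_0$ and $\epsilon>0$. There is a self-adjoint
$K\in\W_0\odot\W_0\odot M_2(\mathbb C)$ with $\|\delta(K)\|\le\epsilon$ such that, for
$c\in\{b,\tilde b\}$, the operator
\[
e(c)=e^{-iK}(c\otimes1\otimes1)e^{iK}-1\otimes c\otimes1
\]
satisfies $(\omega_R\otimes\hat\omega)\left(e(c)^*e(c)+e(c)e(c)^*\right)\le\epsilon^2$.
\end{lemma}

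\dimo Every automorphism of the injective III$_1$ factor with separable predual is
approximately inner (Kawahigashi, Sutherland and Takesaki\cite{KST}, Theorem 1, a result
announced by Connes). We apply this to the flip $\phi$ of $\R\bar\otimes\R$. There are
unitaries $u_n$ with $\|\chi(u_n\cdot u_n^*)-\chi\phi\|\to0$ for every normal functional
$\chi$. Since $\phi=\phi^{-1}$, the same holds for $u_n^*$. In particular $u_nxu_n^*$ and
$u_n^*xu_n$ converge to $\phi(x)$ for every $x$, $\sigma$-weakly and hence strongly*.

The state $\omega=\omega_R\otimes\omega_R$ is invariant under $\phi$. Let $\Omega,J,\Delta$
be its cyclic vector and modular data. The Powers--St\o rmer inequality in the natural cone
gives
\[
\|(1-\Delta^{1/2})u_n\Omega\|^2=\|u_nJu_nJ\Omega-\Omega\|^2
\le\|\omega(u_n^*\cdot u_n)-\omega\|\to0,
\]
and likewise for $u_n^*$. Call a bounded sequence {\em null} if it tends to $0$ strongly*. The
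dynamics $e^{t\delta}$ is implemented by $\Delta^{-it/\beta}$, so by the spectral theorem
$e^{t\delta}(u_n)-u_n$ is null for each $t$.

By Kaplansky's theorem there are contractions $w_n\in\W_0\odot\W_0$ with $w_n-u_n$ null. Choose
$0\le G\in C_c^\infty(\mathbb R)$ with $\int G=1$ and $\|G'\|_1\le\epsilon/2$. Then
$w_n'=\int G(t)e^{t\delta}(w_n)dt$ satisfies $\|\delta(w_n')\|\le\epsilon/2$, and $w_n'-u_n$ is
null by dominated convergence. Let $v_n\in\W_0\odot\W_0$ be a Riemann sum within $1/n$ of
$w_n'$ in the graph norm of $\delta$, and put
\[
K_n=\frac\pi2\begin{pmatrix}0&v_n\\ v_n^*&0\end{pmatrix},\qquad
I_n=\begin{pmatrix}0&u_n\\ u_n^*&0\end{pmatrix}.
\]
For large $n$ we have $\|\delta(K_n)\|\le\epsilon$.

The bounded sequences whose left and right products with null sequences are null form a
$C^*$-algebra, in which the null sequences are a closed ideal. It contains the constant
sequences. It also contains $(u_n)$, because $\omega(u_n^*\cdot u_n)$ and
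$\omega(u_n\cdot u_n^*)$ tend to $\omega$ in norm. In the $2\times2$ matrices over the quotient
we have $K_n=\frac\pi2I_n$ and $I_n^2=1$, hence $e^{iK_n}=iI_n$. Therefore
$e^{-iK_n}(x\otimes1)e^{iK_n}$ equals ${\rm diag}(u_nxu_n^*,u_n^*xu_n)$, and so
$\phi(x)\otimes1$, up to a null sequence. We take $K=K_n$ with $n$ large.
\qed

\begin{definition}
A {\em sampling sequence} consists, for each $n\ge1$, of a cube $\Lambda$ of side at least
$n$, an initial state $\rho$ and times $t_1,\dots,t_n$ with $t_1\ge n$ and
$t_{r+1}-t_r\ge n$. All these objects depend on $n$. We put
\[
\mu_{r,y}=\rho\,\tau^\Lambda_{t_r}\theta_y,\qquad
\Av u=\frac1{n|\Lambda|}\sum_{r=1}^n\sum_{y\in\Lambda}u(r,y).
\]
\end{definition}

Fix $a$ and abbreviate $\gamma_y=\gamma^{\Lambda,+}_{(y,a)}$. We first show that the outgoing
field, observed alone, looks thermal.

\begin{lemma}\label{lem-marg}
Along every sampling sequence, $\Av|\rho\tau^\Lambda_{t_r}(\gamma_y(c))-\omega_R(c)|\to0$ for
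all $c\in\W$.
\end{lemma}

\dimo We may assume $c=c^*$, $\|c\|\le1$ and $\omega_R(c)=0$. Let $s_{r,y}$ be the sign of
$\rho\tau^\Lambda_{t_r}(\gamma_y(c))$ and let $c^y=n^{-1}\sum_rs_{r,y}\tau^R_{t_r}(c)$. The
average to be estimated is
\begin{equation}\label{eq-marg}
\frac1{|\Lambda|}\sum_y\rho(\gamma_y(c^y))
=\lim_{T\to+\infty}\frac1{|\Lambda|}\sum_y\rho\tau^\Lambda_T\left(\tau^R_{-T}(c^y)_{(y,a)}\right).
\end{equation}
We have $\|c^y\|\le1$ and
\[
\omega_R((c^y)^2)\le\eta_n^4:=n^{-1}+\sup_{|t|\ge n}|\omega_R(c\,\tau^R_t(c))|\longrightarrow0 .
\]
Let $P^y$ be the spectral projection of $|\tau^R_{-T}(c^y)|$ for $(\eta_n,\infty)$. Then
$\omega_R(P^y)\le\eta_n^2$. Since $\omega_R$ is faithful and $\nu$ is normal,
$\nu(P^y_{(0,a)})\le\eta_n'$ for a sequence $\eta_n'\to0$ independent of $y$ and $T$. By
(\ref{eq-ent}) with $X=\{0\}$ and (\ref{eq-reg}), the quantity (\ref{eq-marg}) is at most
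$\eta_n+(C_0+\log2)/\log(1/\eta_n')$.
\qed

A defect also involves the correlations between the field and the spins. These are the subject
of the next theorem, which is the central step of the paper.

\begin{theorem}\label{th-defect}
Along every sampling sequence, $\Av|\mu_{r,y}(Z)|\to0$ for every defect $Z$.
\end{theorem}

\dimo Sites within a bounded distance from the boundary of $\Lambda$ have vanishing density.
So we may assume $j=(0,a)$ in (\ref{eq-defect}), and consider only those $y\in\Lambda$ with
$\theta_yA\in\A_\Lambda$. By Proposition \ref{prop-fields} (2) we may also replace $\theta_yZ$ by
\[
Z_y=\theta_y(A)\,\gamma^{\Lambda,\pm}_{(y,a)}(\tilde b)
-\gamma^{\Lambda,\pm}_{(y,a)}(b)\,\theta_y(A)\in\A_\Lambda .
\]
We normalise $\|A\|\le1$ and $\|b\|+\|\tilde b\|\le1$, so that $\|Z_y\|\le1$. For $p=(r,y)$ put
$Z_p=\tau^\Lambda_{t_r}(Z_y)$. We have to show that $\Av|\rho(Z_p)|\to0$.

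{\em Step 1: incoming defects.} By Proposition \ref{prop-fields} (1), up to an error $O(1/n)$
in norm,
\[
Z_p=A'\,\tau^R_{t_r}(\tilde b)_{(y,a)}-\tau^R_{t_r}(b)_{(y,a)}\,A',\qquad
A'=\tau^\Lambda_{t_r}(\theta_yA).
\]
The state $\rho$ vanishes on the right-hand side, because it is the product of the KMS state
$\omega_R$ on the reservoir $(y,a)$ and a state on the rest.

From now on $Z$ is outgoing. Fix $\epsilon>0$, take $K$ from Lemma \ref{lem-swap}, and define
\[
K_p=(\tau^\Lambda_{t_r}\gamma_y\otimes\id)(K)\in\A_\Lambda\bar\otimes\hat\R,\qquad
U_p=e^{iK_p},\qquad
\E_p(B)=(\id\otimes\hat\omega)\left(U_p^*(B\otimes1)U_p\right).
\]
Each $\E_p$ is a normal unital completely positive map on $\A_\Lambda$.

{\em Step 2: $\E_p$ removes the defect.} Put
$A'=U_p^*(\tau^\Lambda_{t_r}(\theta_yA)\otimes1)U_p$ and
$e_p(c)=(\tau^\Lambda_{t_r}\gamma_y\otimes\id)(e(c))$. Then
\[
U_p^*(Z_p\otimes1)U_p=\left(A'(1\otimes\tilde b\otimes1)-(1\otimes b\otimes1)A'\right)
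+A'e_p(\tilde b)-e_p(b)A' .
\]
The map $\id\otimes\hat\omega$ annihilates the term in brackets, by the KMS property of
$\hat\omega$. With $\chi_p=\rho\tau^\Lambda_{t_r}\gamma_y$, the Schwarz inequality gives
\[
|\rho(\E_pZ_p)|\le(\chi_p\otimes\hat\omega)\left(e(\tilde b)^*e(\tilde b)\right)^{1/2}
+(\chi_p\otimes\hat\omega)\left(e(b)e(b)^*\right)^{1/2}.
\]
The operators $e(c)$ lie in the norm closure of $\W\odot\hat\R$, which $\id\otimes\hat\omega$
maps into $\W$. Lemmas \ref{lem-swap} and \ref{lem-marg} therefore yield
\begin{equation}\label{eq-step2}
\limsup_n\Av|\rho(\E_pZ_p)|\le2\epsilon .
\end{equation}

{\em Step 3: $\E_p$ costs little work.} We claim that, for every normal state $\mu$ on
$\A_\Lambda$,
\begin{equation}\label{eq-work}
S(\mu\E_p|\omega_\Lambda)\le S(\mu|\omega_\Lambda)+2\beta\epsilon .
\end{equation}
Since $\gamma_y$ intertwines $\tau^R$ and $\tau^\Lambda$, we have
$\|\delta(U_p)\|\le\|\delta(K_p)\|\le\epsilon$ for the dynamics $\tau^\Lambda\otimes\hat\tau$.
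Put $\omega=\omega_\Lambda\otimes\hat\omega$. The state $\omega(U_p\cdot U_p^*)$ is KMS for the
generator $\delta+i[P,\cdot]$, where $P=-iU_p^*\delta(U_p)$. As the algebra is a factor, it
equals $\omega^P$. Thus
\[
S(\mu\E_p|\omega_\Lambda)\le S\left((\mu\otimes\hat\omega)(U_p^*\cdot U_p)\big|\omega\right)
=S(\mu\otimes\hat\omega|\omega^P),
\]
and (\ref{eq-work}) follows from (\ref{eq-S3}) and (\ref{eq-S1}).

{\em Step 4: $\E_p$ does not disturb later or distant observations.} Put
$X_p=Z_p-\E_pZ_p$. We claim that, if $p'=(r',y')$ with $r'\le r$, then
\begin{equation}\label{eq-dist}
\|\E_{p'}X_p-X_p\|\le C\,(1+|y-y'|+t_r-t_{r'})^{-d-2},
\end{equation}
where $C$ depends on $Z$ and $K$ but not on $n,p,p'$. The left-hand side is at most
$\|[K_{p'},X_p\otimes1]\|$. Moreover, for $B\in\A_\Lambda$,
\[
\|[B,X_p]\|\le2\|[B,Z_p]\|+2\|[B\otimes1,K_p]\| .
\]
Since $K$ is a finite sum of elementary tensors, the Leibniz rule reduces the estimate to a
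fixed finite number of commutators
\[
[\gamma_{y'}(b'),\tau^\Lambda_t(\theta_yA)],\qquad[\gamma_{y'}(b'),\gamma_y(\tau^R_t(b''))],
\]
with $b',b''\in\W_0$ and $t=t_r-t_{r'}\ge0$. The first is bounded by Proposition
\ref{prop-fields} (3). The second vanishes if $y\ne y'$ and is bounded by (\ref{eq-free}) if
$y=y'$. This proves (\ref{eq-dist}).

{\em Step 5: the free energy is finite.} Fix an integer $\ell\ge1$, let $n\ge\ell$, and divide
the sites into $\ell^d$ classes modulo $\ell\Z^d$. For one class, number the pairs $(r,y)$ as
$p=1,\dots,p_*$ in such a way that $r$ does not decrease. Define states on $\A_\Lambda$ by
\[
\rho_0=\rho,\qquad\rho_p=\tfrac12(\rho_{p-1}+\rho_{p-1}\E_p),
\]
and let $D_p=\|\rho_{p-1}-\rho_{p-1}\E_p\|$. By (\ref{eq-S2}) and (\ref{eq-work}),
\[
S(\rho_p|\omega_\Lambda)\le S(\rho_{p-1}|\omega_\Lambda)+\beta\epsilon-\tfrac18D_p^2 .
\]
Summing over $p$ and using (\ref{eq-ent}) we get
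$\sum_pD_p^2\le8C_0|\Lambda|+8\beta\epsilon p_*$. Adding up the classes,
\begin{equation}\label{eq-budget}
\Av D_p^2\le8C_0\ell^d/n+8\beta\epsilon .
\end{equation}
On the other hand $|\rho_{p-1}(X_p)|\le D_p$ and, by (\ref{eq-dist}),
\[
|\rho(X_p)-\rho_{p-1}(X_p)|\le\frac12\sum_{p'<p}\|\E_{p'}X_p-X_p\|
\le C\sum_{0\ne z\in\Z^{d+1}}(\ell|z|)^{-d-2}\le C'/\ell,
\]
with $C'$ independent of $n$ and $\ell$. Since $Z_p=X_p+\E_pZ_p$, the bounds (\ref{eq-step2})
and (\ref{eq-budget}) give
\[
\limsup_n\Av|\rho(Z_p)|\le2\epsilon+\sqrt{8\beta\epsilon}+C'/\ell .
\]
We conclude by letting first $\ell\to\infty$ and then $\epsilon\to0$.
\qed

\section{Approach to equilibrium}\label{s-main}

Throughout this section the model is irreducible.

\begin{theorem}\label{th-finite}
Let $\U\supset\K$ and $\U'\supset\Kinv$ be weakly* open sets of states and let $\epsilon>0$.
There is an integer $M$ with the following property. For every cube $\Lambda$ of side at least
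$M$ and every initial state $\rho$, there are $M$ intervals of unit length outside which all
$t\ge0$ satisfy:
\begin{enumerate}
\item $\rho\tau^\Lambda_t\theta_y\in\U$ for at least $(1-\epsilon)|\Lambda|$ sites $y\in\Lambda$;
\item $|\Lambda|^{-1}\sum_{y\in\Lambda}\rho\tau^\Lambda_t\theta_y\in\U'$.
\end{enumerate}
\end{theorem}

\dimo It suffices to treat the two assertions separately. Suppose that one of them fails for
every $M$. A set of times which is not covered by $2n^2$ unit intervals contains $n$ points at
distance at least $n$ from each other and from $0$. So there is a sampling sequence such that
the assertion fails at each $t_r$. Let $X_h=[-h,h]^d\cap\Z^d$ for $h\ge1$.

$(1)$ Put $c_h=2^{h+1}C_0|X_h|/\epsilon$. Fix $h_0$ and a finite set $\mathcal Z$ of defects.
By (\ref{eq-ent}) and Markov's inequality, the fraction of pairs $(r,y)$ for which
$S_{X_h}(\mu_{r,y}|\nu_{X_h})>c_h$ for some $h\le h_0$ is at most $\epsilon/2+o(1)$. The
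fraction with $\mu_{r,y}\notin\U$ exceeds $\epsilon$. By Theorem \ref{th-defect} we can
therefore choose, for each large $n$, a state $\mu_{r,y}\notin\U$ which is $c_h$-regular on
$X_h$ for $h\le h_0$, in such a way that $\mu_{r,y}(Z)\to0$ for $Z\in\mathcal Z$. A weak* limit
point lies outside $\U$, has the same regularity and vanishes on $\mathcal Z$.

These conditions are weakly* closed. By compactness there is a state $\mu\notin\U$ satisfying
them for all $h_0$ and $\mathcal Z$ at once. It is locally normal, so $\mu\in\K$ by Theorem
\ref{th-DB-KMS}. This is a contradiction.

$(2)$ Let $\bar\mu_r=|\Lambda|^{-1}\sum_y\mu_{r,y}\notin\U'$. Given $\mathcal Z$, Theorem
\ref{th-defect} allows us to choose $r=r(n)$ with $\bar\mu_r(Z)\to0$ for $Z\in\mathcal Z$. A
limit point is translation invariant, lies outside $\U'$ and vanishes on $\mathcal Z$. By
(\ref{eq-ent}) it is $C_0|X_h|$-regular on every $X_h$. The same compactness argument gives an
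element of $\Kinv$ outside $\U'$, again a contradiction.
\qed

For example, $\U$ may be the set of states whose density matrix on a given $\Sp_X$ is at
distance less than $\epsilon$ from that of some KMS state.

\begin{theorem}\label{th-infinite}
Let $\rho$ be a translation invariant initial state. Every weak* limit point of $\rho\tau_t$ as
$t\to+\infty$ belongs to $\Kinv$.
\end{theorem}

\dimo For fixed $t$, Theorem \ref{th-known} (2) gives
\begin{equation}\label{eq-lim}
|\Lambda|^{-1}\sum_{y\in\Lambda}\rho\tau^\Lambda_t\theta_y\longrightarrow\rho\tau_t
\end{equation}
weakly* as the side of the cube $\Lambda$ tends to infinity. By (\ref{eq-ent}), $\rho\tau_t$ is
$C_0|X|$-regular on every cube $X$. Hence a limit point $\mu$ is locally normal, and it is
clearly translation invariant.

Suppose that $|\mu(Z)|>\eta>0$ for some defect $Z$. Then $|\rho\tau_t(Z)|>\eta$ for arbitrarily
large $t$. For each $n$ choose $n$ such times, spaced as in a sampling sequence. Then use
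(\ref{eq-lim}) to choose $\Lambda$ so large that $\Av|\mu_{r,y}(Z)|>\eta$. This contradicts
Theorem \ref{th-defect}. Thus $\mu\in\Kinv$ by Theorem \ref{th-DB-KMS}.
\qed

In particular $\Kinv$ is not empty, and $\rho\tau_t$ converges whenever $\Kinv$ is a single
state. For $A=A^*\in\Sp_X$ let $A_\Lambda=\sum_{y+X\subset\Lambda}\theta_yA$. The pressure of
the coupled system in a field conjugate to $A$ is, up to an additive constant,
\[
p_A(s)=\limsup_\Lambda|\Lambda|^{-1}z_{\nu_\Lambda}(H_\Lambda+sA_\Lambda),
\]
with $\Lambda$ running over growing cubes. It is a finite convex function, because
(\ref{eq-S3}) gives $z_\omega(P)=\sup_\mu(-S(\mu|\omega)-\beta\mu(P))$.

\begin{corollary}\label{cor}
Let $\rho$ be a translation invariant initial state.
\begin{enumerate}
\item If $p_A$ is differentiable at $0$, then
$\lim_{t\to+\infty}\rho(\tau_t(A))=-p_A'(0)/\beta$.
\item If $d=1$, then $\K$ is a single state and $\rho\tau_t$ converges weakly* to it.
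\end{enumerate}
\end{corollary}

\dimo We use standard equilibrium arguments; the one for (2) is due to Araki\cite{Ar}. Let
$\mu\in\K$, and let $B_\Lambda$ be the sum of the $\Phi(X)$ with $X$ meeting both $\Lambda$ and
its complement. The state $\mu$ extends to a faithful normal KMS state on the von Neumann
algebra of its GNS representation. The dynamics perturbed by $-B_\Lambda$ coincides with
$\tau^\Lambda$ on the factor $\A_\Lambda$, so $\mu^{-B_\Lambda}$ restricts to $\omega_\Lambda$
there. By (\ref{eq-S3}) and monotonicity,
\begin{equation}\label{eq-gibbs}
S_\Lambda(\mu|\omega_\Lambda)\le2\beta\|B_\Lambda\|,\qquad
S_\Lambda(\omega_\Lambda|\mu)\le2\beta\|B_\Lambda\| .
\end{equation}

$(1)$ Applying (\ref{eq-S3}) twice we find
\[
0\le S_\Lambda\left(\mu\big|\nu_\Lambda^{H_\Lambda+sA_\Lambda}\right)
=S_\Lambda(\mu|\omega_\Lambda)+\beta s\mu(A_\Lambda)
+z_{\nu_\Lambda}(H_\Lambda+sA_\Lambda)-z_{\nu_\Lambda}(H_\Lambda).
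\]
Since $\|B_\Lambda\|=o(|\Lambda|)$, every $\mu\in\Kinv$ satisfies
$p_A(s)-p_A(0)\ge-\beta s\mu(A)$ for all $s$. Hence $\mu(A)=-p_A'(0)/\beta$, and Theorem
\ref{th-infinite} applies.

$(2)$ Now $\|B_\Lambda\|$ is bounded over intervals. If $\mu,\mu'\in\K$ were disjoint, there
would be projections $P_\Lambda\in\A_\Lambda$ with $\mu'(P_\Lambda)\to0$ and
$\mu(P_\Lambda)\to1$. But (\ref{eq-gibbs}), through the inequality
$\chi(P)\log(1/\chi'(P))\le S(\chi|\chi')+\log2$, gives first $\omega_\Lambda(P_\Lambda)\to0$
and then $\mu(P_\Lambda)\to0$. So no two elements of $\K$ are disjoint. A non-trivial central
projection would split a KMS state into two disjoint ones, so every element of $\K$ is a factor
state. Any $\mu,\mu'\in\K$ are normal KMS states on the factor of $(\mu+\mu')/2$, and therefore
coincide.
\qed

\begin{remark}\rm
Our proof gives no explicit bound on $M$ and does not locate the exceptional intervals in
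Theorem \ref{th-finite}. When several phases coexist, Theorem \ref{th-infinite} does not decide
whether $\rho\tau_t$ has a single limit point.
\end{remark}

\section{Irreducible models}\label{s-ex}

We check Definition \ref{def-irr} in some cases. Let $\mathfrak B$ be the smallest algebra with
the properties listed there, and let $\sigma^1,\sigma^2,\sigma^3$ be the Pauli matrices.

\begin{example}\rm\label{ex-full}
Suppose that $Q_1,\dots,Q_m$ generate $M_q(\mathbb C)$. The real Lie algebra generated by the
$iQ_a$ is contained in $\mathfrak u(q)$, so it is the sum of its centre and its derived algebra.
The centre consists of scalars. Hence the iterated commutators of the $Q_a$ generate
$M_q(\mathbb C)$, and the model is irreducible for every $\Phi$. For spin $1/2$ one may take
$Q_1=\lambda\sigma^1$ and $Q_2=\lambda\sigma^3$ with any real $\lambda\ne0$.
\end{example}

\begin{example}\rm
The dissipative quantum Ising model has one reservoir per site, with $Q=\lambda\sigma^3$, and
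\[
H=-J\sum_{\langle x,y\rangle}\sigma^3_x\sigma^3_y-h\sum_x\sigma^1_x,\qquad h\lambda\ne0 .
\]
Here $[H,Q_x]$ is a non-zero multiple of $\sigma^2_x$, and $[Q_x,\sigma^2_x]$ is a non-zero
multiple of $\sigma^1_x$. The results of Section \ref{s-main} therefore hold in every dimension
and at every temperature, for Ohmic, sub-Ohmic and super-Ohmic reservoirs.
\end{example}

\begin{example}\rm
The reservoirs may be arbitrarily sparse. Divide the spin $1/2$ Heisenberg chain into blocks of
length $L$, regarded as sites. In each block couple two adjacent spins as in Example
\ref{ex-full} and leave the others uncoupled. If $\mathfrak B$ contains the algebras of the
spins $x-1$ and $x$, then it contains $[H,\sigma_x^a]$ and hence
$\sum_b[\sigma^b_x,\sigma^a_x]\sigma^b_{x+1}$. Taking matrix elements with respect to the spin
$x$ we obtain $\sigma^b_{x+1}\in\mathfrak B$ for $b\ne a$. By induction the model is
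irreducible for every $L\ge2$.
\end{example}

Some condition of this kind is necessary, as the last example shows.

\begin{example}\rm
Take the Heisenberg model with the single coupling operator $Q=\lambda\sigma^3$. If all the spins
point up at time $0$, they do so at all times, since the total magnetisation is conserved in
every finite volume. A KMS state is faithful on each $\Sp_X$, so no limit point is a KMS state.
\end{example}

\end{document}
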